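\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,hyperref}

\title{Block structure, spherical codes, and densities of distance
avoiding sets in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{52C10, 52C17, 42B10, 05C15}

\newcommand{\defi}[1]{\textit{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chim}{\chi_{\mathrm{m}}}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that, up to a factor $e^{o(n)}$, the densest measurable sets in
$\R^n$ avoiding the unit distance are unions of blocks of diameter
less than~$1$ at mutual distance more than~$1$. This bounds their
density in terms of spherical codes. For large $n$ the density is at
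most $2.447^{-n}$, and so the chromatic number of $\R^n$ is at least
$2.447^n$; the best base known before was~$2$. If the classical lower
bound for the kissing number has the right exponential order, then our
bound matches the known constructions and the true base is
$3\sqrt3/2=2.598\ldots$.
\end{abstract}

\maketitle

\section{Introduction}

A set $A\subseteq\R^n$ \defi{avoids the unit distance} if
$\|x-y\|\ne1$ for all $x,y\in A$. If $A$ is measurable, its
\defi{upper density} is
$\limsup_{T\to\infty}\vol(A\cap[-T,T]^n)/(2T)^n$. We write $m_1(\R^n)$
for the supremum of the upper densities of measurable sets avoiding the
unit distance. This paper concerns the rate at which $m_1(\R^n)$ decays.

Following Keleti, Matolcsi, Oliveira, and Ruzsa~\cite{KMOR}, we say
that a set has \defi{block structure} if it is a union of measurable
\defi{blocks}, with points of one block at distance less than~$1$ and
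points of different blocks at distance more than~$1$. Such a set avoids
the unit distance. Our main theorem is an asymptotic converse.

\begin{theorem}\label{th:main}
Let $\eta>0$ and let $n$ be sufficiently large in terms of~$\eta$.
Suppose that a measurable subset of $\R^n$ avoids the unit distance and
has upper density $\delta\ge0.38^n$. Then there is a periodic set with
block structure whose density is at least $e^{-\eta n}\delta$.
\end{theorem}

Nearly extremal sets satisfy the hypothesis on $\delta$, because
\begin{equation}\label{eq:lower}
m_1(\R^n)\ge\frac14\Bigl(\frac{2}{3\sqrt3}\Bigr)^n,
\qquad \frac{2}{3\sqrt3}=0.3849\ldots.
\end{equation}
In this form the inequality is due to Davies~\cite[Theorem~1]{Dav2}.
The base was first found by Hoffman~\cite{Hof}, improving the base
$1/3$ of Larman and Rogers~\cite{LR}.

We prove Theorem~\ref{th:main} in Section~\ref{sec:main}.
Section~\ref{sec:density} derives upper bounds for $m_1(\R^n)$ and
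discusses how far they are from the truth, and
Section~\ref{sec:coloring} deals with colorings.

Oliveira and Vallentin~\cite[Theorem~1.1]{OV} bounded the density of
distance avoiding sets by a linear program. For one distance its
optimal value is $(\sqrt{e/2}+o(1))^{-n}$, where
$\sqrt{e/2}=1.165\ldots$. The polynomial method gives the bases $1.207$
(Frankl and Wilson~\cite{FW}) and $1.239$ (Raigorodskii~\cite{Rai}).
Bachoc, Passuello, and Thiery~\cite{BPT} combined the two approaches
and reached $1.268$. The best previous result is the recent bound
$m_1(\R^n)\le(2+o(1))^{-n}$ of Davies~\cite{Dav1}. Koshelev, Kupavskii,
and Voronov~\cite{KKV} also report the base~$2$ for the chromatic
number. For sets with block structure the bound $2^{-n}$ was proved
in~\cite{KMOR}. Whether extremal planar sets consist of clusters is
discussed by Cohen and Mani~\cite{CM}.

Let $M(n,\theta)$ be the largest number of unit vectors in $\R^n$ with
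pairwise angles at least~$\theta$.

\begin{theorem}\label{th:density}
For every fixed $\theta\in(0,\pi]$,
\begin{equation}\label{eq:codes}
m_1(\R^n)\le e^{o(n)}\,M(n+1,\theta)
\Bigl(1+\frac1{\sin(\theta/2)}\Bigr)^{-n}.
\end{equation}
In particular, $m_1(\R^n)\le2.447^{-n}$ for all sufficiently large~$n$.
\end{theorem}

Davies~\cite{Dav1} conjectured that one of the two bases $2$ and
$3\sqrt3/2$ is the true one. Theorem~\ref{th:density} excludes the
first. For $\theta=\pi/3$ it bounds $m_1(\R^n)$ by $3^{-n+o(n)}$ times
the kissing number. This matches~\eqref{eq:lower} unless the classical
lower bound $(2/\sqrt3+o(1))^n$ for the kissing number can be improved
exponentially. We do not determine the base unconditionally.
Proposition~\ref{pr:packing} shows that a proof of the value
$3\sqrt3/2$ would also bound the sphere packing density by
$2^{-0.64n}$. Our results are asymptotic and give nothing new in small
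dimensions.

The \defi{chromatic number} $\chi(\R^n)$ is the least number of sets
avoiding the unit distance that cover $\R^n$. The \defi{measurable
chromatic number} $\chim(\R^n)$ is defined in the same way with
measurable sets. Clearly $m_1(\R^n)\chim(\R^n)\ge1$, and
Davies~\cite[Theorem~1.1]{Dav1} proved that $\chi(\R^n)=\chim(\R^n)$
for $n\ge4$. On the exponential scale, coloring and density turn out to
be the same problem.

\begin{theorem}\label{th:coloring}
We have $\chim(\R^n)=e^{o(n)}/m_1(\R^n)$. Moreover,
$\chi(\R^n)\ge2.447^n$ for all sufficiently large~$n$.
\end{theorem}

The proof of Theorem~\ref{th:main} starts, as does~\cite{OV}, from the
Fourier transform of the autocorrelation function, but uses it only to
show that distances close to~$1$ are very rare. We cut the given set
into pieces and replace the points of each piece by local averages,
defined through optimal transport. This loses almost no volume and
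makes a large part of each piece, its \defi{core}, behave like a
connected set. Since distances can hardly cross the forbidden value,
two cores are either entirely near or entirely far from each other.
Finally, if cores have many near neighbors, then the density is
below~$0.38^n$.

Some ingredients are borrowed. The use of convexity in
Lemma~\ref{le:smoothing}(b) is modeled on self-averaging arguments for
spin glasses (see~\cite{Pan}). Lemma~\ref{le:blocks} combines the
Brunn--Minkowski argument of~\cite{KMOR} with Blichfeldt's
idea~\cite{Bli} of allowing bounded overlap. No novelty is claimed for
Lemma~\ref{le:gap}.

\section{Proof of the main theorem}\label{sec:main}

We write $B(x,R)$ for an open ball, $v_n$ for the volume of the unit
ball, and $\gamma$ for the standard Gaussian measure on $\R^n$ and for
its density. The \defi{variance} of a random vector $X$ is
$\E\|X-\E X\|^2$. Standard Gaussian vectors $g,g'$ are
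\defi{$\tau$-correlated} if $g'=\tau g+\sqrt{1-\tau^2}\,\xi$, where,
here and below, $\xi$ is an independent standard Gaussian vector.

We need the following known facts.

\begin{enumerate}
\item[(F1)] (Brenier~\cite{Bre}, McCann~\cite{McC}.) Let
$K\subseteq B(0,1)$ have positive volume. There is a convex
$1$-Lipschitz function $\varphi$ on $\R^n$ such that $\nabla\varphi$
maps $\gamma$ to the uniform distribution on~$K$. Almost everywhere
$\det D^2\varphi(x)=\gamma(x)\vol K$, where $D^2\varphi$ is the
absolutely continuous part of the Hessian. The singular part is
positive semidefinite.

\item[(F2)] (See~\cite[Chapter~11]{OD}.) A $1$-Lipschitz function of a
standard Gaussian vector has variance at most~$1$. If $g,g'$ are
$\tau$-correlated, $0\le\tau<1$, and $E$ is a Borel set, then
$\gamma(E)^2\le\Pr(g,g'\in E)\le\gamma(E)^{2/(1+\tau)}$.

\item[(F3)] (Fathi~\cite{Fat}.) If $\mu,\nu$ are probability measures
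and $\mu$ has mean zero, then
$W_2(\mu,\nu)^2\le2H(\mu|\gamma)+2H(\nu|\gamma)$. Here $W_2$ is the
quadratic Wasserstein distance and $H$ is relative entropy.

\item[(F4)] (Rogers~\cite{Rog}.) For $1\le T\le2$, a ball of radius $T$
can be covered by $O(n^{5/2})\,T^n$ unit balls.
\end{enumerate}

\subsection{Five lemmas}

The first lemma is the only place where we use that the unit distance
is avoided.

\begin{lemma}\label{le:gap}
Let $n\ge3$ and let $A\subseteq\R^n$ be compact and avoid the unit
distance. Let $X,X'$ be independent and uniformly distributed on
subsets of $A$ of volume $V>0$. Then, for $0<\kappa\le1/2$,
\[
\Pr\bigl(\,\bigl|\|X-X'\|^2-1\bigr|<\kappa\,\bigr)
\le 8n\,v_{n-1}\,\kappa^{\lfloor(n-1)/2\rfloor}/V.
\]
\end{lemma}

\begin{proof}
Put $a=(n-1)/2$, $k=\lfloor a\rfloor$, and
$F(u)=\Pr(\|X-X'\|^2\le u)$. The Fourier transform of the ball of
radius $\sqrt u$ at $y$ is $v_{n-1}\int(u-s^2)_+^a\cos(s\|y\|)\,ds$. If
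$f_1,f_2$ are the densities of $X,X'$, then Plancherel's formula gives
\[
F(u)=v_{n-1}\int(u-s^2)_+^a\,h(s)\,ds,\quad
h(s)=\frac1{(2\pi)^n}\int\widehat{f_1}(y)\overline{\widehat{f_2}(y)}
\cos(s\|y\|)\,dy,
\]
and $|h|\le\|f_1\|_2\|f_2\|_2=1/V$. So $F$ has $k$ continuous
derivatives, and for $0<u\le2$
\[
\frac{|F^{(k)}(u)|}{k!}\le\frac{v_{n-1}}{V}\binom ak
\int_{-\sqrt u}^{\sqrt u}(u-s^2)^{a-k}\,ds\le\frac{4nv_{n-1}}V.
\]
Since $A$ is compact, $F$ is constant near $u=1$. Taylor's formula at
$1$ now bounds $F(1+\kappa)-F(1-\kappa)$ as claimed.
\end{proof}

The next lemma constructs the local averages.

\begin{lemma}\label{le:smoothing}
For $\eps,\zeta\in(0,1)$ there is a constant $c_0$ with the following
property. Let $n$ be large and let $K\subseteq B(0,1)$ have positive
volume. Then there are probability measures $\mu_g$ on $K$, indexed by
$g\in\R^n$ and with means $\psi(g)$, and a Borel set $G$ with
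$\gamma(G)\ge1/4$, such that:
\begin{enumerate}
\item[(a)] $\int\mu_g\,d\gamma(g)$ is the uniform distribution on $K$;
\item[(b)] $\int|e\cdot(x-\psi(g))|\,d\mu_g(x)\le\zeta$ for all
$g\in G$ and all unit vectors $e$;
\item[(c)] the image under $\psi$ of $\gamma$ restricted to $G$ has
density at most $(1-\eps)^{-n}/\vol K$;
\item[(d)] $\E\|\psi(g)-\psi(g')\|^2\le c_0(1-\tau)$ for
$\tau$-correlated $g,g'$ and $0\le\tau<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\varphi$ from (F1) and let
$f_t(b)=\E\nabla\varphi(b+\sqrt{1-t}\,\xi)$. Put $L=8/\zeta$ and
$h=\zeta e^{-L^2}/4$, and fix integers $i_0\ge\log_2(1/\eps)$ and
$i_1\ge i_0+10/h^2$. If $W_t$ is standard Brownian motion, then
$f_t(W_t)$ is a martingale of norm at most~$1$. Its increments are
orthogonal. Hence there is an $i$ with $i_0\le i<i_1$ such that
$t=1-2^{-i}$ and $t'=1-2^{-i-1}$ satisfy
\[
\E\|f_{t'}(W_{t'})-f_t(W_t)\|^2\le h^2/10.
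\]
Let $\sigma^2=1-t$ and write $b=\sqrt t\,g$. Let $\mu_g$ be the law of
$\nabla\varphi(b+\sigma\xi)$. Then $\psi(g)=f_t(b)$, and (a) holds. Let
$G$ consist of those $g$ for which
\[
\|g\|^2\ge n\quad\text{and}\quad
\E\|f_{t'}(b+\sigma\xi/\sqrt2)-f_t(b)\|^2\le h^2.
\]
By Markov's inequality, $\gamma(G)\ge1/2-o(1)-1/10\ge1/4$.

To prove (b), fix $g\in G$. Shifting $\xi$ gives
\[
f_t(b+y)-f_t(b)=\E\Bigl[\bigl(f_{t'}(b+\sigma\xi/\sqrt2)-f_t(b)\bigr)
\,e^{\sqrt2\,y\cdot\xi/\sigma-\|y\|^2/\sigma^2}\Bigr].
\]
By Cauchy--Schwarz, this has norm at most $he^{L^2}=\zeta/4$ when
$\|y\|\le L\sigma$. Now let $y=L\sigma e$ and $Z=b+\sigma\xi$. By
convexity,
\[
e\cdot\nabla\varphi(Z)\le Y:=\frac{\varphi(Z+y)-\varphi(Z)}{L\sigma}.
\]
We have $\E Y=\int_0^1e\cdot f_t(b+sy)\,ds\le e\cdot\psi(g)+\zeta/4$.
Moreover, $Y$ is a $(2/L)$-Lipschitz function of~$\xi$, so
$\E|Y-\E Y|\le\zeta/4$ by (F2). Thus the positive part of
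$e\cdot(\nabla\varphi(Z)-\psi(g))$ has expectation at most $\zeta/2$.
This variable has mean zero, and (b) follows.

For (c), note that $\psi$ is the gradient of a smooth convex function,
and that $D\psi(g)-\sqrt t\;\E D^2\varphi(b+\sigma\xi)$ is positive
semidefinite. The concavity of $\log\det$ and (F1) give
\[
\det D\psi(g)\ge t^{n/2}(2\pi)^{-n/2}e^{-(t\|g\|^2+\sigma^2n)/2}\vol K
\quad\text{for all $g$}.
\]
Hence $\psi$ is injective, and
$\det D\psi(g)\ge(1-\eps)^n\gamma(g)\vol K$ when $\|g\|^2\ge n$. A
change of variables proves (c).

Finally, let $\nabla\varphi=\sum_kT_k$ be the Hermite expansion, so
that $\sum_k\|T_k\|_2^2\le1$ and $\psi=\sum_kt^{k/2}T_k$. Then
\[
\E\|\psi(g)-\psi(g')\|^2=2\sum_kt^k(1-\tau^k)\|T_k\|_2^2
\le2(1-\tau)\sup_kkt^k\le\frac{2(1-\tau)}{1-t}.
\]
So (d) holds with $c_0=2^{i_1+1}$.
\end{proof}

The third lemma passes from correlated pairs to independent pairs. It
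will take the place of connectedness.

\begin{lemma}\label{le:connected}
Let $\Lambda$ be a finite measure on $\R^n$, let $\ell>0$, let
$\psi\colon\R^n\to\R^n$ and $G\subseteq\R^n$ be Borel, and put
$\Delta(g,g')=\Lambda\bigl(B(\psi(g),\ell)\mathbin\triangle
B(\psi(g'),\ell)\bigr)$. If $g,g'$ are $\tau$-correlated and
$0\le\tau<1$, then
\[
\E\bigl[1_G(g)1_G(g')e^{-\Delta(g,g')}\bigr]\le
\Bigl(\iint_{G\times G}e^{-\Delta}\,d\gamma\,d\gamma\Bigr)^{a},
\qquad a=\frac{1-\tau}{1+\tau}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be a Poisson process with intensity $\Lambda$. Partition $G$
into classes $E$ according to the set $\Pi\cap B(\psi(g),\ell)$. Two
given points $g,g'\in G$ lie in the same class with probability
$e^{-\Delta(g,g')}$. For fixed $\Pi$, (F2) and H\"older's inequality
give
\[
\sum_E\Pr(g,g'\in E)\le\sum_E\gamma(E)^{1+a}
\le\Bigl(\sum_E\gamma(E)^2\Bigr)^a.
\]
Now average over $\Pi$ and use Jensen's inequality.
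\end{proof}

\begin{lemma}\label{le:santalo}
Let $Y,Y'$ be bounded random vectors with densities at most $1/U$. Put
$a=\E Y$ and $\omega=nU^{2/n}/(2\pi e)$. Then $\E\|Y-a\|^2\ge\omega$,
and $Y,Y'$ can be coupled so that
\[
\E\|Y-Y'\|^2\ge\E\|Y-a\|^2+\E\|Y'-a\|^2+2\omega.
\]
\end{lemma}

\begin{proof}
Both vectors have entropy at least $\log U$. The first claim holds
because Gaussians maximize entropy for given variance. For the second,
apply (F3) to the laws of $h(Y-a)$ and $h(a-Y')$, where
$h^2=2\pi eU^{-2/n}$. The second moments cancel, and the optimal
coupling satisfies
\[
h^2\,\E\,(Y-a)\cdot(a-Y')\ge2\log(h^nU)-n\log2\pi=n.
\]
It remains to expand $\|(Y-a)+(a-Y')\|^2$.
\end{proof}

\begin{lemma}\label{le:blocks}
Let $D_1,\dots,D_N$ be nonempty measurable subsets of a cube of side
$T$ whose mutual distances are at least~$\ell>0$. Let
$\theta\in(0,\pi]$ and $R=\ell/(2\sin(\theta/2))$. Then
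\[
\sum_j\bigl((\vol D_j)^{1/n}+Rv_n^{1/n}\bigr)^n\le
M(n+1,\theta)\,(T+2R)^n.
\]
\end{lemma}

\begin{proof}
By the Brunn--Minkowski inequality, the $j$th term is at most the
volume of $D_j+B(0,R)$. Suppose that $z$ lies in $k$ of these sets.
Then $B(z,R)$ contains $k$ points at mutual distances at least~$\ell$.
Lift them vertically to the upper hemisphere of radius $R$ in
$\R^{n+1}$. Distances do not decrease, so $k\le M(n+1,\theta)$.
\end{proof}

\subsection{Construction of the blocks}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix a sufficiently small $\eps>0$, and let $n$ be large in terms
of~$\eps$. Constants in $O(\cdot)$ are absolute. We write $f\lesssim g$
for $f\le e^{O(\eps)n}g$. This notation absorbs powers of $n$ and
constants that depend only on~$\eps$.

\medskip\noindent\textit{Step 1: Pieces.}
By averaging and inner regularity, there are a cube $Q$ of side $n$ and
a compact set $A\subseteq Q$ that avoids the unit distance and has
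$\vol A\ge\delta n^n/2$. Put $r=1/\sqrt2$. Repeatedly choose a ball of
radius $r$ that contains the largest volume of what remains of $A$, and
remove this piece. Stop when less than half of $A$ remains.

Averaging over the centers in a cube of side $n+2$ shows that every
piece has volume at least $\delta r^nv_n/(4e^2)\ge3^{-n}r^nv_n/30$. The
volumes of the pieces therefore lie in at most $2n$ ranges $(W,2W]$,
each with $W\ge3^{-n}r^nv_n/60$. Keep only the pieces in the range of
largest total volume, which is at least $\delta n^n/(8n)$. When the
first of them was chosen, all of them were still present. So their
union has volume at most $2W$ in every ball of radius~$r$.

Let $z_j$ be the center of the ball that defines the $j$th piece kept.
Inside this piece choose a set $K_j$ of volume $V=W/n$ on which
$\|x-z_j\|^2$ varies by at most $1/n$. Write $V=\rho^nv_n$, and let $J$
be the set of indices. The sets $K_j$ are disjoint,
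$1/5\le\rho\le r$, and
\begin{equation}\label{eq:pieces}
|J|\,V\gtrsim\delta n^n,\qquad
\sum_{j\in J}\vol\bigl(K_j\cap B(z,r)\bigr)\le2nV
\quad\text{for all $z$}.
\end{equation}

\medskip\noindent\textit{Step 2: Local averages.}
Put
\[
\beta=(\eps/20)^8,\qquad\kappa=\beta^2/200,\qquad\zeta=\kappa/50,
\qquad c=\kappa/4.
\]
Since $V\ge5^{-n}v_n$ and $5\sqrt{5\kappa}<\beta$, Lemma~\ref{le:gap}
shows that independent uniform points $X\in K_j$ and $X'\in K_k$
satisfy
\begin{equation}\label{eq:gap1}
\Pr\bigl(\,\bigl|\|X-X'\|^2-1\bigr|<5\kappa\,\bigr)\le\beta^n/2.
\end{equation}

Apply Lemma~\ref{le:smoothing} to each $K_j$, with $z_j$ as the origin,
to get $\mu_{j,g}$, $\psi_j$, and $G_j$. The variance of $\mu_{j,g}$
lies in $[0,1/2]$, and this interval is covered by at most $1/\kappa$
intervals of length~$\kappa$. We use the pigeonhole principle twice, to
shrink the sets $G_j$ and then to shrink $J$ by a factor of at
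most~$1/\kappa$. After this, $\gamma(G_j)\ge c$, and there is one
$\alpha\ge0$ such that the variance of $\mu_{j,g}$ lies in
$[\alpha,\alpha+\kappa]$ for all $j\in J$ and $g\in G_j$. The
inequalities~\eqref{eq:pieces} remain valid.

Let $\lambda_j$ be the image under $\psi_j$ of $\gamma$ restricted to
$G_j$. It is concentrated on $B(z_j,r)\cap Q$, has mass between $c$
and~$1$, and has density at most $(1-\eps)^{-n}/V$. In particular
$\lambda_j(B(z_j,1/6))<c$, so $\|\psi_j(g)-z_j\|\ge1/6$ for some
$g\in G_j$. This forces $\alpha\le1/2-1/36$. Hence
\[
\ell:=\sqrt{1-2\alpha}\quad\text{lies in }[1/5,1].
\]
The local averages almost avoid the distance~$\ell$: we claim that for
all $j,k\in J$
\begin{equation}\label{eq:gap2}
(\lambda_j\otimes\lambda_k)\bigl\{(x,y):
\bigl|\|x-y\|^2-\ell^2\bigr|\le\kappa\bigr\}\le\beta^n.
\end{equation}

Indeed, let $g\in G_j$ and $g'\in G_k$ be such that $x=\psi_j(g)$ and
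$y=\psi_k(g')$ form such a pair. Let $X,X'$ be independent with laws
$\mu_{j,g}$, $\mu_{k,g'}$. Then $\E\|X-X'\|^2$ is $\|x-y\|^2$ plus the
two variances, so it lies in $[1-\kappa,1+3\kappa]$. For a fixed
point~$w$,
\[
\|X-w\|^2=\|X-z_j\|^2+2(X-z_j)\cdot(z_j-w)+\|z_j-w\|^2.
\]
By Lemma~\ref{le:smoothing}(b), the mean absolute deviation of
$\|X-w\|^2$ from its expectation is at most $1/n+2\zeta\|z_j-w\|$.
Apply this conditionally on $X'$, with $w=X'$. The conditional
expectation is $\|X'-x\|^2$ plus a constant, and we apply the same
estimate to it, now for $X'$ and $w=x$. Both $\|z_j-X'\|$ and
$\|z_k-x\|$ are at most~$4$. So the mean absolute deviation of
$\|X-X'\|^2$ is at most $2/n+16\zeta\le\kappa/2$. Therefore
$|\|X-X'\|^2-1|<5\kappa$ with probability at least $1/2$. Integrating
over $g,g'$ and using Lemma~\ref{le:smoothing}(a) and~\eqref{eq:gap1}
proves~\eqref{eq:gap2}.

\medskip\noindent\textit{Step 3: Cores.}
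Call $j,k\in J$ \defi{close} if $\|z_j-z_k\|\le3$. Then
$K_k\subseteq B(z_j,4)$, so at most $20^n$ indices are close to~$j$.
Let $\Lambda_j$ be the sum of the $\lambda_k$ over these indices, and
put
\[
\Delta_j(x,x')=\Lambda_j\bigl(B(x,\ell)\mathbin\triangle
B(x',\ell)\bigr),\qquad p=(20\beta)^{n/2}.
\]
If $\|x-x'\|\le\kappa/3$, then $\Delta_j(x,x')$ is at most
\[
h_j(x):=\Lambda_j\bigl\{y:\bigl|\|x-y\|^2-\ell^2\bigr|\le\kappa\bigr\},
\]
and $\int h_j\,d\lambda_j\le p^2$ by~\eqref{eq:gap2}.

Choose $\tau\in(0,1)$, depending only on $\eps$, with
$9c_0(1-\tau)/\kappa^2\le c^2/4$. Let $g,g'$ be $\tau$-correlated. By
(F2) they both lie in $G_j$ with probability at least $c^2$. By
Lemma~\ref{le:smoothing}(d), $\|\psi_j(g)-\psi_j(g')\|>\kappa/3$ with
probability at most $c^2/4$. Using $e^{-s}\ge1-s$, we get
\[
\E\bigl[1_{G_j}(g)1_{G_j}(g')\,e^{-\Delta_j(\psi_j(g),\psi_j(g'))/p}
\bigr]\ge3c^2/4-p\ge c^2/2.
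\]
Lemma~\ref{le:connected}, applied to $\Lambda_j/p$, gives
$\iint e^{-\Delta_j/p}\,d\lambda_j\,d\lambda_j\ge2c_1$, where $c_1>0$
depends only on~$\eps$. So there is a point $x_j$ for which the set
\[
S_j=\{x\in B(z_j,r)\cap Q:\Delta_j(x,x_j)\le np\}
\]
has $\lambda_j(S_j)\ge2c_1-e^{-n}\ge c_1$. By the triangle inequality,
$\Delta_j\le2np$ on $S_j\times S_j$.

Let $j,k$ be close. Split $S_j\times S_k$ into the set $E_0$ of pairs
at distance less than $\ell$ and its complement $E_1$. If
$(x,y)\in E_0$ and $(x',y')\in E_1$, then
\[
y\in B(x,\ell)\setminus B(x',\ell)\quad\text{or}\quad
x'\in B(y,\ell)\setminus B(y',\ell).
\]
Each of the two conditions defines a set of quadruples of measure at
most $2np$. Hence the product of the
$(\lambda_j\otimes\lambda_k)$-measures of $E_0$ and $E_1$ is at most
$4np$. By the choice of~$\beta$,
\begin{equation}\label{eq:onesmall}
\min_{i=0,1}(\lambda_j\otimes\lambda_k)(E_i)\le
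2\sqrt n\,(20\beta)^{n/4}<(\eps/10)^{2n}.
\end{equation}

Define the \defi{core}
\[
C_j=\bigl\{x\in S_j:\lambda_j(S_j\cap B(x,\eps))\ge(\eps/10)^n\bigr\}.
\]
The set $S_j$ is covered by at most $(5/\eps)^n$ balls of radius
$\eps/2$. Each of them that meets $S_j\setminus C_j$ contains less than
$(\eps/10)^n$ of the measure of $S_j$. So
$\lambda_j(C_j)\ge c_1-2^{-n}\ge c_1/2$.

A pair in $C_j\times C_k$ at distance less than $\ell-2\eps$ would give
$E_0$ measure at least $(\eps/10)^{2n}$. A pair at distance more than
$\ell+2\eps$ would do the same for $E_1$. By~\eqref{eq:onesmall} these
cannot both occur. If $j,k$ are not close, all distances between their
cores exceed~$1$. Thus for all $j,k\in J$,
\begin{equation}\label{eq:dichotomy}
\text{the distances between $C_j$ and $C_k$ are all $\le\ell+2\eps$ or
all $\ge\ell-2\eps$.}
\end{equation}
We call $j$ and $k$ \defi{joined} if the first alternative holds. Every
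$j$ is joined to itself, since $0<\ell-2\eps$.

Let $\nu_j$ be the restriction of $\lambda_j$ to $C_j$, normalized to a
probability measure. Its density is at most $(1-2\eps)^{-n}/V$. In
particular $\vol C_j\ge(1-2\eps)^nV$.

\medskip\noindent\textit{Step 4: The number of joined cores.}
Let $a_j$ be the mean of $\nu_j$ and put
$q_{jk}=\int\|y-a_j\|^2\,d\nu_k(y)$. We use Lemma~\ref{le:santalo} with
$U=(1-2\eps)^nV$. Since $nv_n^{2/n}\to2\pi e$, we have
$\omega=\rho^2+O(\eps)$. For joined $j,k$ the lemma gives
$q_{jj}\ge\omega$ and $q_{jj}+q_{jk}+2\omega\le(\ell+2\eps)^2$. Hence
\begin{equation}\label{eq:moments}
q_{jk}\le\ell^2-3\rho^2+O(\eps),\qquad
2q_{jj}\le\ell^2-2\rho^2+O(\eps).
\end{equation}

Average the measures $\mu_{k,g}$, with respect to $\gamma$, over those
$g\in G_k$ for which $\psi_k(g)\in C_k$. The result is a probability
measure on $K_k$, and its density is at most $2/(c_1V)$ by
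Lemma~\ref{le:smoothing}(a). Its second moment about $a_j$ is at most
$q_{jk}+\alpha+\kappa$. If $j,k$ are joined, this is at most
$R_0^2-\eps$, for a number $R_0$ that is independent of $j,k$ and
satisfies
\[
2R_0^2=1+\ell^2-6\rho^2+O(\eps),\qquad R_0^2\le2.
\]
Markov's inequality now gives
$\vol(K_k\cap B(a_j,R_0))\ge\eps c_1V/4$. On the other hand,
by~\eqref{eq:pieces} and (F4),
\[
\sum_{k\in J}\vol\bigl(K_k\cap B(a_j,R_0)\bigr)\lesssim
V\max\{1,R_0/r\}^n.
\]
So the number of indices joined to $j$ is $\lesssim d$, where
\[
d=\max\{1,\,1+\ell^2-6\rho^2\}^{n/2}.
\]
A greedy choice yields a set $I\subseteq J$, with no two distinct
elements joined, such that
\begin{equation}\label{eq:independent}
|I|\,V\gtrsim\delta n^n/d.
\end{equation}
By~\eqref{eq:dichotomy}, the cores $C_j$ with $j\in I$ have mutual
distances at least $\ell-2\eps$.

\medskip\noindent\textit{Step 5: We have $d=1$.}
Suppose not. Then $u=\sqrt2\rho/\ell$ satisfies $3u^2<1$, and
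\[
d^{2/n}=1+\ell^2(1-3u^2)\le2-3u^2.
\]
Apply Lemma~\ref{le:blocks} with $\theta=\pi/2$ to the cores indexed
by~$I$. As $M(n+1,\pi/2)=2n+2$, we get $|I|\,V(1+1/u)^n\lesssim n^n$.
Together with~\eqref{eq:independent} this gives
\[
\delta\lesssim\Bigl(\frac{u^2(2-3u^2)}{(1+u)^2}\Bigr)^{n/2}.
\]
By the inequality of arithmetic and geometric means,
$1+u\ge3(u/4)^{1/3}$. The function $u^{4/3}(2-3u^2)$ is largest at
$u^2=4/15$. So the fraction is at most
$\frac2{15}(\frac{16}{15})^{2/3}<\frac17$. Since $1/7<0.38^2$, this
contradicts $\delta\ge0.38^n$ when $\eps$ is small.

\medskip\noindent\textit{Step 6: Blocks.}
The cores indexed by $I$ have diameter at most $\ell+2\eps$ and mutual
distances at least $\ell-2\eps$. It remains to make the first quantity
smaller than the second. Put $s=\sqrt\eps$ and, for $j\in I$,
\[
C_j'=\{y\in C_j:\|y-a_j\|^2\le q_{jj}+\eps\},\qquad
D_j=(1-s)C_j'+sa_j\subseteq Q.
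\]
By Markov's inequality $\nu_j(C_j')\ge\eps$, so
$\vol D_j\gtrsim(1-s)^nV$. Two points of $D_j$ have squared distance at
most
\[
(1-s)^2(\ell+2\eps)^2=(1-2s)\ell^2+O(\eps).
\]

A point $x=(1-s)y+sa_j$ of $D_j$ is the mean of a random point of
$C_j$, which equals $y$ with probability $1-s$ and otherwise has
law~$\nu_j$. By~\eqref{eq:moments}, the variance of this random point
is
\[
s(1-s)\|y-a_j\|^2+sq_{jj}\le s(\ell^2-2\rho^2)+O(\eps).
\]
Let $x\in D_j$ and $x'\in D_k$ with $j\ne k$, and take the two
corresponding random points independent. Their distance is always at
least $\ell-2\eps$. Their mean squared distance is $\|x-x'\|^2$ plus
the two variances. Therefore
\[
\|x-x'\|^2\ge(1-2s)\ell^2+4s\rho^2-O(\eps).
\]

Let $\ell_0^2=(1-2s)\ell^2+2s\rho^2$, so that $1/6\le\ell_0\le1$. For
small $\eps$ the term $2s\rho^2\ge2\sqrt\eps/25$ dominates the errors
$O(\eps)$. Repeat the sets $D_j$ with period $(n+2)\Z^n$ and scale
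by~$1/\ell_0$. We obtain a set with period $L\Z^n$, $L\le6(n+2)$, in
which
\begin{equation}\label{eq:slack}
\text{blocks have diameter $\le1-\eps$ and mutual distances
$\ge1+\eps$.}
\end{equation}
By~\eqref{eq:independent} and Step~5, its density is at least
$e^{-O(\sqrt\eps)n}\delta$. Choosing $\eps$ small in terms of $\eta$
completes the proof.
\end{proof}

\section{Upper bounds for the density}\label{sec:density}

We use the bound of Kabatiansky and Levenshtein~\cite{KL} (see also
\cite[Chapter~9]{CS}). For fixed $\theta\in(0,\pi/2)$ it states that
\begin{equation}\label{eq:KL}
\frac1n\log M(n,\theta)\le(1+x)\log(1+x)-x\log x+o(1),\qquad
x=\frac{1-\sin\theta}{2\sin\theta}.
\end{equation}
For fixed $\theta\le\pi/3$ they also proved that
\begin{equation}\label{eq:KL2}
M(n,\theta)\le\bigl(2^{-0.599}/\sin(\theta/2)+o(1)\bigr)^n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:density}]
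By Theorem~\ref{th:main} and~\eqref{eq:lower}, it suffices to
prove~\eqref{eq:codes} for the upper density of a set $E$ with block
structure. Let $D_1,\dots,D_N$ be the nonempty intersections of its
blocks with $[-T,T]^n$, and let $R=1/(2\sin(\theta/2))$. The
isodiametric inequality gives $\vol D_j\le2^{-n}v_n$. So
Lemma~\ref{le:blocks} yields
\[
(1+2R)^n\vol(E\cap[-T,T]^n)\le M(n+1,\theta)\,(2T+2R)^n.
\]
Letting $T\to\infty$ proves~\eqref{eq:codes}.

Now take $\cos\theta=1/9$, so that $1+1/\sin(\theta/2)=5/2$. Then
$x=0.003115\ldots$ in~\eqref{eq:KL}, and the right-hand side
of~\eqref{eq:KL} is less than $0.0212$ for large~$n$. Finally,
$\frac52e^{-0.0212}>2.447$.
\end{proof}

The choice $\theta=\pi/2$ needs no estimate beyond
$M(n+1,\pi/2)=2n+2$, and it already gives the base
$1+\sqrt2=2.414\ldots$.

\subsection{The remaining gap}

Taking $\theta=\pi/3$ in~\eqref{eq:codes} and comparing
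with~\eqref{eq:lower}, we get
\[
\frac14\Bigl(\frac2{\sqrt3}\Bigr)^n\le3^nm_1(\R^n)\le
e^{o(n)}M(n+1,\pi/3).
\]
The left-hand side has the exponential order of the
Chabauty--Shannon--Wyner lower bound for the kissing number
(see~\cite[Chapter~1]{CS}). So an exponential improvement
of~\eqref{eq:lower} would improve that bound exponentially as well.

In the other direction, let $P_n$ be the optimal density of a sphere
packing in~$\R^n$. The following proposition applies the trimming
construction of~\cite{Dav2} to the centers of a packing instead of
random centers.

\begin{proposition}\label{pr:packing}
We have $m_1(\R^n)\ge(1-o(1))(3/5)^nP_n$.
\end{proposition}

\begin{proof}
Take the centers of a periodic packing of balls of diameter $5/3$ with
density $(1-o(1))P_n$. For each center $z$, keep those points
$x\in B(z,1/2)$ that satisfy
\[
(x-z)\cdot\frac{z'-z}{\|z'-z\|}<\frac{\|z'-z\|-1}2
\]
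for all other centers~$z'$. The points kept form a set with block
structure. A center at distance $D\ge2$ removes nothing. A center at
distance $D<2$ removes a cap, which lies in a ball of radius
$\frac12\sqrt{D(2-D)}$ and so makes up at most a fraction
$(D(2-D))^{n/2}$ of $B(z,1/2)$.

By~\eqref{eq:KL2} and the lifting in the proof of
Lemma~\ref{le:blocks}, for fixed $D\ge5/3$ and large $n$ there are at
most $(0.793D)^n$ centers within distance $D$ of~$z$. Cover $[5/3,2]$
by finitely many intervals $[D,D+0.001]$ with $5/3\le D<2$. The centers
at distances in one such interval remove at most a fraction
\[
\bigl(0.793\,(D+0.001)\sqrt{D(2-D)}\bigr)^n\le0.99^n,
\]
because the left-hand side is largest at $D=5/3$. So each ball
$B(z,1/2)$ keeps a fraction $1-o(1)$ of its volume.
\end{proof}

Hence, if~\eqref{eq:lower} has the right base, then
$P_n\le(10/(9\sqrt3)+o(1))^n$, which is less than $2^{-0.64n}$ for
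large~$n$. The bound of Kabatiansky and Levenshtein is
$2^{-(0.599+o(1))n}$, and as far as we know no bound as strong as
$2^{-0.64n}$ has been proved. Deciding whether the base is $3\sqrt3/2$
thus requires, whatever the answer, an exponential improvement for
kissing numbers or for sphere packings.

\section{Colorings}\label{sec:coloring}

The upper bound in Theorem~\ref{th:coloring} follows by the usual
covering with random translates, as in~\cite{Dav2}. The margin
in~\eqref{eq:slack} is what makes this possible.

\begin{proof}[Proof of Theorem~\ref{th:coloring}]
The inequality $\chim(\R^n)\ge1/m_1(\R^n)$ holds because every color
class avoids the unit distance. With Theorem~\ref{th:density} and
Davies's identity $\chi(\R^n)=\chim(\R^n)$, it gives
$\chi(\R^n)\ge2.447^n$ for large~$n$.

For the upper bound, fix $\eta>0$. By~\eqref{eq:lower} and the proof of
Theorem~\ref{th:main}, for large $n$ there is a set $E$ of density
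$\delta_0\ge e^{-\eta n}m_1(\R^n)/2$ and period $L\Z^n$, with
$L\le6(n+2)$, that satisfies~\eqref{eq:slack} for some
$\eps=\eps(\eta)$. The open set $E^+=E+B(0,\eps/3)$ avoids the unit
distance.

Choose a grid of at most $n^{2n}$ points in $\R^n/L\Z^n$ such that
every point is at distance less than $\eps/3$ from the grid. Take
$\lceil n^2/\delta_0\rceil$ independent uniformly random translates
of~$E$. They miss some grid point with probability at most
$n^{2n}e^{-n^2}<1$. So some choice of translates covers the grid, and
the corresponding translates of $E^+$ cover $\R^n$. Hence
$\chim(\R^n)\le\lceil2n^2e^{\eta n}/m_1(\R^n)\rceil$. As $\eta$ was
arbitrary, the theorem follows.
\end{proof}

\end{document}
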